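\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\cH{{\mathcal H}}
\def\cK{{\mathcal K}}
\def\one{{\mathbf 1}}
\def\sm{\setminus}
\def\eps{\varepsilon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Stability and lifting for lamplighter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

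\begin{abstract}
Let $A$ be a nontrivial finite abelian group and $\Gamma$ a finitely generated sofic group. We prove that if $\Gamma$ is not amenable then the lamplighter group $A\wr\Gamma$ is stable neither in permutations nor in the Hilbert--Schmidt norm, even very flexibly, and that its full $C^*$-algebra fails the local lifting property. This applies to $(\Z/2\Z)\wr F_2$. It yields groups with the Haagerup property and without the local lifting property, among them Thompson's groups $\mathbf T$ and $\mathbf V$. In the other direction, $A\wr\Gamma$ is stable in permutations whenever $\Gamma$ is virtually polycyclic. So for $\Gamma<\GL_d(\Z)$ the lamplighter group is stable in permutations exactly when $\Gamma$ is amenable.
\end{abstract}

\tableofcontents

\section{Introduction}

Must permutations, or unitary matrices, which nearly satisfy the relations of a group lie near ones which satisfy them exactly? This question has been studied intensively in recent years; see for instance \cite{BLT19, BL20, Io20, ISW20, LL22, Is23, LV24, DV26}. Becker, Lubotzky and Thom \cite{BLT19} translated its permutation version, for amenable groups, into a question about invariant random subgroups. Those of the lamplighter groups had been analyzed by Bowen, Grigorchuk and Kravchenko \cite{BGK15}. Levit and Lubotzky \cite{LL22} proved that $A\wr\Gamma$ is stable in permutations when $A$ and $\Gamma$ are finitely generated abelian groups, and they raised the possibility of replacing $\Gamma$ by other amenable groups. Hilbert--Schmidt stability of $A\wr\Z^d$ is due to Levit and Vigdorovich \cite{LV24}. A polynomial rate for the classical lamplighter group was obtained by Dogon and Vidick \cite{DV26}.

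We first fix some terminology. Let $G$ be a countable group. An {\em almost action} of $G$ is a sequence of maps $\rho_n:G\to\Sym(\Omega_n)$, with $\Omega_n$ finite, such that for all $g,g'\in G$ the permutations $\rho_n(g)\rho_n(g')$ and $\rho_n(gg')$ differ at $o(|\Omega_n|)$ points. The group is {\em stable in permutations} if for every almost action there are actions $\sigma_n$ of $G$ on $\Omega_n$ such that, for each $g$, the permutations $\sigma_n(g)$ and $\rho_n(g)$ differ at $o(|\Omega_n|)$ points of $\Omega_n$. If $\sigma_n$ is allowed to act on any finite set containing $\Omega_n$, we get the weaker notion of {\em very flexible} stability \cite{BL20}.

There are parallel notions for maps $\rho_n:G\to U(d_n)$. Errors are now measured by $d_n^{-1/2}\|\cdot\|_2$, where $\|x\|_2^2=\tr(x^*x)$. For very flexible {\em Hilbert--Schmidt stability} one asks that $\rho_n$ be close to the compression to $\C^{d_n}$ of a finite dimensional unitary representation.

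The problem considered here is: for which groups $\Gamma$ is the lamplighter group $A\wr\Gamma=(\oplus_\Gamma A)\rtimes\Gamma$ stable? The first non-amenable case is $(\Z/2\Z)\wr F_2$, where $F_2$ is the free group of rank two. We know of no earlier result that decides it, for any of the notions above. We will prove:

\begin{theorem}\label{thm:main1}
Let $A$ be a nontrivial finitely generated abelian group, let $\Gamma$ be a finitely generated group which has a non-amenable sofic quotient, and let $G=A\wr\Gamma$. There are a finite set $\Sigma\subset G$, a constant $c>0$ and an almost action $\rho_n:G\to\Sym(\Omega_n)$ such that
$$\max_{g\in\Sigma}\|\sigma(g)V-V\rho_n(g)\|_2\ge c\,|\Omega_n|^{1/2}$$
for every $n$, every unitary representation $\sigma$ of $G$ on a Hilbert space $\cH_\sigma$ and every isometry $V:\ell^2(\Omega_n)\to\cH_\sigma$. In particular $G$ is not very flexibly stable, either in permutations or in the Hilbert--Schmidt norm.
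\end{theorem}

The closest earlier result is Ioana's theorem \cite{Io20} that $F_2\times\Z$ is not very flexibly stable in permutations. That group is a quotient of $\Z\wr F_2$. However, the corresponding quotient of $(\Z/2\Z)\wr F_2$ is virtually free, and Ioana's obstruction concerns permutations only.

In Theorem \ref{thm:main1} the representation $\sigma$ may be infinite dimensional. This has a consequence for the full group $C^*$-algebra $C^*(G)$. Recall that a unital $C^*$-algebra has Kirchberg's {\em local lifting property} (LLP) \cite{Ki93} if every unital completely positive map from it to a quotient $\mathcal B/J$ has, on each finite dimensional operator subsystem, a unital completely positive lift to $\mathcal B$. The full $C^*$-algebras of amenable groups and of free groups have the LLP; see \cite{BO08}.

\begin{theorem}\label{thm:main2}
Let $A\ne\{e\}$ and $\Gamma$ be countable groups. Suppose that $\Gamma$ contains $F_2$, or that $\Gamma$ is sofic and not amenable. Then $C^*(A\wr\Gamma)$ does not have the LLP. Hence, for $A$ amenable and $\Gamma$ sofic, $C^*(A\wr\Gamma)$ has the LLP if and only if $\Gamma$ is amenable.
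\end{theorem}

Groups without the LLP were found by Thom \cite{Th10} and by Ioana, Spaas and Wiersma \cite{ISW20}, whose examples include $\Z^2\rtimes \mathrm{SL}_2(\Z)$. Those proofs rest on property (T) or on its relative version. In contrast, $(\Z/2\Z)\wr F_2$ has the Haagerup property \cite{CSV12}. Theorem \ref{thm:main2} also shows that the LLP fails for Thompson's groups $\mathbf T$ and $\mathbf V$ (Proposition \ref{prop:thompson}), which are finitely presented and have the Haagerup property \cite{Fa03}.

On the amenable side we have the following answer to the suggestion of Levit and Lubotzky.

\begin{theorem}\label{thm:main3}
If $A$ is a finite abelian group and $\Gamma$ is virtually polycyclic then $A\wr\Gamma$ is stable in permutations.
\end{theorem}

\begin{corollary}\label{cor:linear}
Let $A$ be a nontrivial finite abelian group and $\Gamma$ a finitely generated subgroup of $\GL_d(\Z)$. Then the following are equivalent: $A\wr\Gamma$ is stable in permutations; it is very flexibly stable in permutations; $C^*(A\wr\Gamma)$ has the LLP; $\Gamma$ is amenable.
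\end{corollary}

For polycyclic groups we use the block construction of \cite[\S3]{BGK15}. There a shift-invariant random subgroup of $\oplus_\Z A$ is intersected with a long block of coordinates, the line is refilled with such blocks, and the result is averaged over shifts. The purpose in \cite{BGK15} is to show that ergodic measures are dense. We prove Theorem \ref{thm:main3} by applying the same operation to a F\o lner block which is a fundamental domain for a finite quotient.

Theorem \ref{thm:main1} says that such blocks are also necessary. To prove it we cut the set of lamps into pieces and take a product over the pieces, which are the colour classes of a colouring in which nearby sites get different colours. Lamps of different colours commute, and lamps of one colour behave like free generators. Suppose that this almost action is close to a representation. The commuting lamps of that representation can be measured simultaneously, and the outcome can be used to prepare two copies of the system. This gives an almost invariant vector for the doubled almost action. Because $\Gamma$ has no F\o lner sets, the doubled almost action has a spectral gap which rules that vector out.

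Several ingredients come from elsewhere. The spectral gap uses the strong convergence theorem of Bordenave and Collins \cite{BC19}, applied to one tensor factor at a time in the manner of Magee and Thomas \cite{MT23}. The underlying isoperimetric estimate is in the spirit of Erschler's work on wreath products \cite{Er03}. The doubling step is a form of the principle, familiar in quantum information theory, that measurement outcomes can be copied while entanglement cannot.

We leave open the description of all amenable groups $\Gamma$ for which $A\wr\Gamma$ is stable. Since $\Gamma$ is a retract of $A\wr\Gamma$ it has to be stable itself, and this already fails for some solvable groups \cite{BLT19}.

\subsection{Plan of the paper}

Notation and quoted results are collected in \S\ref{sec:prelim}. Theorem \ref{thm:main3} is proved in \S\ref{sec:IRS}. In \S\ref{sec:LLP} we derive Theorem \ref{thm:main2} and Corollary \ref{cor:linear} from Theorems \ref{thm:main1} and \ref{thm:main3}. The proof of Theorem \ref{thm:main1} occupies \S\ref{sec:almost}.

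\section{Preliminaries}\label{sec:prelim}

Let $A$ be abelian. We write $N=\oplus_\Gamma A$ additively and let $\Gamma$ act by $(\gamma n)(x)=n(\gamma^{-1}x)$. The product in $G=A\wr\Gamma$ is $(n,\gamma)(n',\gamma')=(n+\gamma n',\gamma\gamma')$, and $\pi:G\to\Gamma$ is the projection. For $T\subset\Gamma$ let $N_T$ be the group of elements of $N$ supported in $T$. We identify $A$ with $N_{\{e\}}$. If $L\lhd\Gamma$ then adding up the lamps in each coset defines a surjection $G\to A\wr(\Gamma/L)$. Its kernel is generated by $L$ and the elements $ln-n$ with $l\in L$, $n\in N$.

An {\em invariant random subgroup} (IRS) of $G$ is a random element of $\Sub(G)\subset\{0,1\}^G$ whose law is invariant under conjugation. It is {\em co-sofic} if its law is a weak* limit of laws of IRS's which almost surely have finite index. The co-sofic laws form a closed convex set.

\begin{theorem}[\cite{BLT19}]\label{thm:BLT}
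A finitely generated amenable group is stable in permutations if and only if all of its IRS's are co-sofic.
\end{theorem}

\begin{lemma}\label{lem:weiss}
Let $\Lambda$ be a countable residually finite amenable group, $\Lambda_0<\Lambda$ a subgroup of finite index, $W\subset\Lambda$ a finite set and $\eps>0$. There are a finite index normal subgroup $\Lambda_1\lhd\Lambda$ contained in $\Lambda_0$, and a transversal $T$ of $\Lambda_1$, such that $\gamma W\subset T$ for all but $\eps|T|$ elements $\gamma\in T$.
\end{lemma}
\begin{proof}
Without the requirement $\Lambda_1<\Lambda_0$ this is a theorem of Weiss \cite{We01}. Let $\Lambda_1',T'$ be given by that theorem. Take for $\Lambda_1$ the normal core of $\Lambda_1'\cap\Lambda_0$, and put $T=UT'$ where $U$ is a transversal of $\Lambda_1$ in $\Lambda_1'$.
\end{proof}

The trace norm $\|\cdot\|_1$ and the Hilbert--Schmidt norm $\|\cdot\|_2$ are never normalized. We will use the Powers--St\o rmer inequality \cite{PS70}: for positive matrices $x,y$,
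\begin{equation}\label{eq:PS}
\|x^{1/2}-y^{1/2}\|_2^2\le\|x-y\|_1 .
\end{equation}

Let $\F$ be a free group of finite rank and $\lambda$ its regular representation. If $\F$ acts on a finite set $X$ with $|X|\ge2$, then the $\Sym(X)$-invariant vectors in $\ell^2(X\times X)$ form a subspace of dimension two. Let $\tau_X$ be the representation of $\F$ on the orthogonal complement of this subspace.

\begin{theorem}[\cite{BC19}]\label{thm:BC}
There are finite $\F$-sets $X^{(n)}$ with $|X^{(n)}|\to\infty$ such that $\limsup_n\|\tau_{X^{(n)}}(f)\|\le\|\lambda(f)\|$ for every $f\in\C[\F]$.
\end{theorem}

More precisely, Bordenave and Collins show that the tensor squares of independent uniform random permutations, restricted to this complement, converge strongly in probability. See \cite{CGTV24} for another proof. A diagonal argument over the $f$ with Gaussian rational coefficients gives the statement above.

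The next lemma is a standard use of exactness; compare \cite{HT05, MT23}. All tensor products of $C^*$-algebras are minimal.

\begin{lemma}\label{lem:tensor}
Let $x$ be a square matrix with entries in $\C[\F^k]$ and let $\eta>0$. There are arbitrarily large finite $\F$-sets $X_1,\dots,X_k$ such that
$$\|(\tau_{X_1}\otimes\dots\otimes\tau_{X_k})(x)\|\le\|\lambda^{\otimes k}(x)\|+\eta.$$
\end{lemma}
\begin{proof}
Write $\tau_n=\tau_{X^{(n)}}$ and let $M_n$ be the matrix algebra in which it takes values. By Theorem \ref{thm:BC} the $\tau_n$ define a $*$-homomorphism $C^*_r(\F)\to\prod M_n/\bigoplus M_n$. If $\mathcal C$ is an exact $C^*$-algebra then
$$\mathcal C\otimes\Big(\prod M_n\Big/\bigoplus M_n\Big)=\Big(\mathcal C\otimes\prod M_n\Big)\Big/\Big(\mathcal C\otimes\bigoplus M_n\Big).$$
Therefore $\limsup_n\|(\mathrm{id}\otimes\tau_n)(y)\|\le\|(\mathrm{id}\otimes\lambda)(y)\|$ for all $y$ in the algebraic tensor product of $\mathcal C$ and $\C[\F]$. Tensor products of matrix algebras and copies of $C^*_r(\F)$ are exact \cite{BO08}. So we can replace the $k$ factors $\lambda$ one after another by some $\tau_n$ with $n$ large, increasing the norm by at most $\eta/k$ each time.
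\end{proof}

\section{Invariant random subgroups of $A\wr\Gamma$}\label{sec:IRS}

In this section $A$ is finite abelian and $\Gamma$ is virtually polycyclic. We show that every IRS of $G=A\wr\Gamma$ is co-sofic, which by Theorem \ref{thm:BLT} proves Theorem \ref{thm:main3}. Subgroups and quotients of $\Gamma$ are again virtually polycyclic, so they are finitely generated, amenable and residually finite.

We begin with the block construction. Weiss' transversals are used for a similar purpose in \cite{LL22}.

\begin{proposition}\label{prop:block}
Let $K$ be a finite normal subgroup of $\Gamma$. Every IRS $H$ of $G$ which is almost surely contained in $N\rtimes K$ is co-sofic.
\end{proposition}
\begin{proof}
Fix a finite set $F\subset G$ and $\eps>0$. We construct a finite index IRS $H'$ such that the laws of $H'\cap F$ and $H\cap F$ are within $\eps$ in total variation. Choose a finite set $W\subset\Gamma$ such that $F\cap(N\rtimes K)\subset N_W\times K$ as sets. Choose a finite index normal subgroup $\Gamma_*\lhd\Gamma$ with $\Gamma_*\cap K=\{e\}$.

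Apply Lemma \ref{lem:weiss} to $\Gamma/K$ and the image of $W$. We take $\Lambda_0$ inside the image of $\Gamma_*$, and so small that it misses the images of the elements of $F\sm(N\rtimes K)$. Let $\Gamma'$ be the preimage of $\Lambda_1$ in $\Gamma_*$, and let $T$ be the preimage in $\Gamma$ of the transversal. Then $\Gamma'$ is normal of finite index, $T$ is a transversal of $\Gamma'$, and $KT=T$. Moreover $\gamma W\subset T$ for all but $\eps|T|$ elements $\gamma\in T$.

The block $G_T=N_T\rtimes K$ is a finite subgroup of $G$. The surjection $\phi:G\to A\wr(\Gamma/\Gamma')$ has finite image and is injective on $G_T$. Put
$$\Phi(H)=\phi^{-1}\big(\phi(H\cap G_T)\big),$$
a subgroup of finite index. Let $n\in N_T$ and $\gamma\in T$ be uniformly random, independent of each other and of $H$. Then $\phi(n\gamma)$ is uniform on $\phi(G)$, so $H'=(n\gamma)^{-1}\Phi(H)n\gamma$ is an IRS. Since $n\in G_T$ we have $n^{-1}\Phi(H)n=\Phi(n^{-1}Hn)$. By invariance of $H$, the law of $H'$ is therefore that of $\gamma^{-1}\Phi(H)\gamma$.

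Suppose that $\gamma W\subset T$, and let $x\in F$. If $x\in N\rtimes K$ then $\gamma x\gamma^{-1}\in G_T$, so $\gamma x\gamma^{-1}$ belongs to $\Phi(H)$ exactly when it belongs to $H$. If $x\notin N\rtimes K$ then $\pi(x)\notin\Gamma'K$, so $\gamma x\gamma^{-1}$ belongs to neither group. Thus $\gamma^{-1}\Phi(H)\gamma$ and $\gamma^{-1}H\gamma$ agree on $F$ with probability at least $1-\eps$. The latter has the law of $H$.
\end{proof}

The general case reduces to this one. The finiteness argument in the next proof has a counterpart for abelian $\Gamma$ in \cite{LL22}.

\begin{proposition}\label{prop:normal}
Let $K$ be any normal subgroup of $\Gamma$. Every IRS $H$ of $G$ with $\pi(H)=K$ almost surely is co-sofic.
\end{proposition}
\begin{proof}
Let $M=H\cap N$. The group $H$ is generated by $M$ and lifts of finitely many generators of $K$. So, given $M$, there are only countably many possibilities for $H$. Conjugation by $N$ fixes $M$, so the conditional law of $H$ given $M$ is almost surely $N$-invariant. Hence the number $d$ of $N$-conjugates of $H$ is almost surely finite. This number is unchanged by conjugation in $G$. After writing the law of $H$ as a countable convex combination we may assume that $d$ is constant.

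Let $r$ be the exponent of $A$. Let $L_0$ be the intersection of all subgroups of $K$ of index at most $d!$, and put
$$L_1=L_0^r[L_0,L_0],\qquad L=L_1^r[L_1,L_1].$$
These are characteristic subgroups of finite index in $K$, and they do not depend on $H$. We claim that $H$ contains the kernel of $G\to A\wr(\Gamma/L)$.

The group $K$ acts on $\bar N=N/M$. For $n\in N$ and $h\in H$ we have $nhn^{-1}h^{-1}=n-\pi(h)n$. So $n$ normalizes $H$ if and only if its image lies in the group $\bar N^K$ of fixed points. Hence $\bar N/\bar N^K$ has order $d$, and $L_0$ acts trivially on it. It follows that $l\mapsto(v\mapsto lv-v)$ is a homomorphism from $L_0$ to $\mathrm{Hom}(\bar N,\bar N^K)$, an abelian group of exponent dividing $r$. Therefore $L_1$ acts trivially on $\bar N$, that is, $ln-n\in M$ for all $l\in L_1$ and $n\in N$.

Now for $l\in L_1$ choose $(n,l)\in H$. The class of $n$ in $\bar N$ depends only on $l$, and this defines a homomorphism $L_1\to\bar N$. It vanishes on $L$, so $L<H$. The claim follows.

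Thus $H$ is the preimage of an IRS of $A\wr(\Gamma/L)$ whose projection is the finite normal subgroup $K/L$. That IRS is co-sofic by Proposition \ref{prop:block}. Taking preimages is continuous and preserves finite index, so $H$ is co-sofic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main3}]
Let $H$ be an IRS of $G$. The map $H\mapsto\pi(H)$ is Borel \cite[\S5]{BGK15}, and $\Gamma$ has countably many subgroups. So $\pi(H)$ almost surely has finitely many conjugates, and we may assume that it is distributed on one finite conjugacy class. Fix $K$ in this class and let $\Gamma_0$ be its normalizer. The group $G_0=N\rtimes\Gamma_0$ is isomorphic to $A^{[\Gamma:\Gamma_0]}\wr\Gamma_0$. The law $\mu_0$ of $H$ conditioned on $\pi(H)=K$ is that of an IRS of $G_0$. By Proposition \ref{prop:normal} it is a limit of $G_0$-invariant measures $\mu_j$ carried by finite index subgroups. The law of $H$ is the average of the conjugates of $\mu_0$ over $G/G_0$. It is therefore the limit of the corresponding averages of the $\mu_j$, which are $G$-invariant.
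\end{proof}

\section{The local lifting property}\label{sec:LLP}

Here we draw the consequences of the inequality in Theorem \ref{thm:main1}. The link between the LLP and almost representations is taken from \cite{ISW20}.

\begin{lemma}\label{lem:dilate}
Let $\rho_n:G\to\Sym(\Omega_n)$ be an almost action and $\Sigma\subset G$ a finite set. Suppose that $G$ is very flexibly stable in one of the two senses, or that $C^*(G)$ has the LLP. Then there are unitary representations $\sigma_n$ and isometries $V_n:\ell^2(\Omega_n)\to\cH_{\sigma_n}$ with
$$\|\sigma_n(g)V_n-V_n\rho_n(g)\|_2^2=o(|\Omega_n|)\qquad(g\in\Sigma).$$
\end{lemma}
\begin{proof}
For an action $\sigma_n$ on a set containing $\Omega_n$ and the obvious isometry, the left side is twice the number of points of $\Omega_n$ at which $\sigma_n(g)$ and $\rho_n(g)$ differ. This settles the permutation case. In general
\begin{align*}
\|\sigma_n(g)V_n-V_n\rho_n(g)\|_2^2&=2\re\tr\big(1-\rho_n(g)^*V_n^*\sigma_n(g)V_n\big)\\
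&\le2|\Omega_n|^{1/2}\|V_n^*\sigma_n(g)V_n-\rho_n(g)\|_2,
\end{align*}
which settles the Hilbert--Schmidt case.

Finally let $\mathcal B=\prod_nB(\ell^2(\Omega_n))$ and let $J$ be the ideal of sequences $(x_n)$ with $\|x_n\|_2^2=o(|\Omega_n|)$. The $\rho_n$ define a $*$-homomorphism $C^*(G)\to\mathcal B/J$. The LLP gives a unital completely positive lift on the operator system generated by $\Sigma$. By Arveson's theorem each coordinate of the lift extends to $C^*(G)$, and by Stinespring's theorem the extension has the form $V_n^*\sigma_n(\cdot)V_n$. The displayed inequality finishes the proof.
\end{proof}

If $G'<G$ then $C^*(G')$ is the range of a conditional expectation on $C^*(G)$. So the LLP passes to subgroups.

\begin{proof}[Proof of Theorem \ref{thm:main2}]
In both cases $\Gamma$ has a finitely generated non-amenable sofic subgroup $\Gamma_0$. Let $A_0$ be a nontrivial cyclic subgroup of $A$. By Theorem \ref{thm:main1} and Lemma \ref{lem:dilate} the LLP fails for the subgroup $A_0\wr\Gamma_0$ of $A\wr\Gamma$. If $A$ and $\Gamma$ are both amenable then so is $A\wr\Gamma$, and the LLP holds.
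\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:linear}]
If $\Gamma$ is amenable then it is virtually solvable by the Tits alternative, hence virtually polycyclic by Mal'cev's theorem. So Theorem \ref{thm:main3} applies and all four conditions hold. Otherwise $\Gamma$ is non-amenable and residually finite, hence sofic, and all four fail by Theorems \ref{thm:main1} and \ref{thm:main2}.
\end{proof}

\begin{proposition}\label{prop:thompson}
The full $C^*$-algebras of Thompson's groups $\mathbf T$ and $\mathbf V$ do not have the LLP.
\end{proposition}
\begin{proof}
As $\mathbf T<\mathbf V$, it is enough to find $\Z\wr F_2$ in $\mathbf T$. Take four disjoint closed dyadic arcs $J_1,\dots,J_4$ in the circle, and let $J$ be the complement of their union. Choose $s,t\in\mathbf T$ which map the complements of $J_1,J_3$ onto the interiors of $J_2,J_4$ respectively. Every nontrivial reduced word in $s,t$ maps $J$ into $J_1\cup\dots\cup J_4$. So $\langle s,t\rangle$ is free and the translates of $J$ are pairwise disjoint. A nontrivial element of $\mathbf T$ supported in $J$ has infinite order, and together with $s,t$ it generates $\Z\wr F_2$.
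\end{proof}

\section{Almost actions of $A\wr\Gamma$}\label{sec:almost}

We now prove Theorem \ref{thm:main1}. Fix a prime $p$, a homomorphism $\theta:A\to\Z/p\Z$ and $a\in A$ with $\theta(a)=1$. Let $S$ be a finite generating set of $\Gamma$, let $F_S$ be the free group on $S$, and put $\Sigma=S\cup\{a\}$. Let $\bar\Gamma$ be a non-amenable sofic quotient of $\Gamma$. There is $h>0$ with
\begin{equation}\label{eq:nonamenable}
\sum_{s\in S}|sT\sm T|\ge h|T|\qquad\textrm{for all finite }T\subset\bar\Gamma .
\end{equation}

\subsection{The construction}

Fix an integer $R\ge1$. Let $k$ be the number of elements of $F_S$ of length at most $R$, and put $m=2pk$. A point $q$ of an $F_S$-set is {\em good} if, for every $w\in F_S$ of length at most $2m$, we have $wq=q$ exactly when $w$ is trivial in $\bar\Gamma$. Since $\bar\Gamma$ is sofic there is a finite $F_S$-set $Q$ in which the set $B$ of points that are not good satisfies $|B|\le|Q|/R$.

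Join $q$ to $wq$ whenever $|w|\le R$ and $wq\ne q$. This graph has degrees less than $k$, so it has a proper colouring $\col:Q\to\{1,\dots,k\}$. Let $\F$ be the free group on the letters $t_{q,l}$, where $q\in Q$ and $l\in\Z/p\Z$. Put $I=(\Z/p\Z)^k$.

\begin{definition}
Let $X_1,\dots,X_k$ be $\F$-sets and $X=X_1\times\dots\times X_k$. For $q\in Q$ of colour $j$, let $a_q$ be the permutation of $I\times X$ which changes only the coordinates $i_j$ and $x_j$, by the rule
$$(i_j,\,x_j)\mapsto\big(i_j+1,\ t_{q,i_j+1}\,t_{q,i_j}^{-1}\,x_j\big).$$
Note that $a_q^p=1$. Define an action $\rho$ of the free product $F_S*A$ on $\Omega(X)=Q\times I\times X$ by
$$\rho(w)(q,u)=(wq,u),\qquad\rho(b)(q,u)=(q,a_q^{\theta(b)}u)$$
for $w\in F_S$, $b\in A$ and $u\in I\times X$.
\end{definition}

\begin{lemma}\label{lem:almost}
For each $R$ make any choice of finite $\F$-sets $X_1,\dots,X_k$. As $R\to\infty$, the actions $\rho$ define an almost action of $G$.
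\end{lemma}
\begin{proof}
The kernel of $F_S*A\to G$ is normally generated by the words $w\in F_S$ that are trivial in $\Gamma$, and by the commutators $[b,w^{-1}b'w]$ with $b,b'\in A$ and $w\in F_S$. A word of the first kind fixes every point over $Q\sm B$ once $R$ is large. Next, $\rho(w^{-1}aw)(q,u)=(q,a_{wq}u)$. If $|w|\le R$ then either $wq=q$, or $wq$ and $q$ have different colours. In both cases $a_{wq}$ commutes with $a_q$. So each of the commutators acts trivially for large $R$.

Thus every element of the kernel moves a proportion of $\Omega(X)$ which tends to zero. Composing $\rho$ with a section $G\to F_S*A$ gives the almost action. We choose the section to be the obvious one on $\Sigma$.
\end{proof}

We will also use the doubled set $\Omega(X\times X)$, obtained from the $\F$-sets $X_j\times X_j$ with their diagonal actions. We write $\rho'$ and $a_q'$ for the resulting permutations. Let $P_j$ be the projection of $\ell^2(\Omega(X\times X))$ onto the vectors which are invariant under the diagonal action of $\Sym(X_j)$ on the factor $X_j\times X_j$. Let $1_B$ be the projection onto the functions supported over $B$. The $P_j$ commute with each other, with $1_B$ and with $\rho'$. Put $\Pi=\prod_j(1-P_j)$.

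Theorem \ref{thm:main1} is a consequence of the next two propositions.

\begin{proposition}\label{prop:gap}
There is $\kappa>0$, independent of $R$, with the following property. For every $R$ there are arbitrarily large finite $\F$-sets $X_1,\dots,X_k$ such that every $f$ in the range of $\Pi$ satisfies
$$\sum_{g\in\Sigma}\|\rho'(g)f-f\|^2+\|1_Bf\|^2\ge\kappa\|f\|^2 .$$
\end{proposition}

\begin{proposition}\label{prop:vector}
Let $X_1,\dots,X_k$ be finite $\F$-sets with at least two elements each. Let $\sigma$ be a unitary representation of $G$ and $V:\ell^2(\Omega(X))\to\cH_\sigma$ an isometry such that
$$\|\sigma(g)V-V\rho(g)\|_2\le\eps|\Omega(X)|^{1/2}\qquad(g\in\Sigma).$$
Then there are a Hilbert space $\cK$ and a unit vector $\xi\in\ell^2(\Omega(X\times X))\otimes\cK$ with
\begin{align*}
\|\rho'(s)\xi-\xi\|^2&\le9\eps^{1/2}\quad(s\in S),&\|\rho'(a)\xi-\xi\|^2&\le9\eps^2,\\
\|P_j\xi\|^2&\le\frac2{|X_j|-1}\quad(1\le j\le k),&\|1_B\xi\|^2&=\frac{|B|}{|Q|}.
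\end{align*}
Here all operators act on the first tensor factor.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
For each $R\ge4/\kappa$ choose the $X_j$ as in Proposition \ref{prop:gap}, so large that $\sum_j2/(|X_j|-1)\le1/2$. By Lemma \ref{lem:almost} we obtain an almost action of $G$. Let $\sigma,V,\eps$ and $\xi$ be as in Proposition \ref{prop:vector}. Then
$$\|\Pi\xi\|^2\ge1-\sum_j\|P_j\xi\|^2\ge\frac12 .$$
The inequality of Proposition \ref{prop:gap} remains true after tensoring with $\cK$, and $\Pi$ commutes with the operators in it. Applying it to $\Pi\xi$ gives
$$\frac\kappa2\le9|S|\eps^{1/2}+9\eps^2+\frac1R .$$
Since $1/R\le\kappa/4$, the number $\eps$ is bounded below by a positive constant which depends only on $\kappa$ and $|S|$. The last assertion of the theorem follows from Lemma \ref{lem:dilate}.
\end{proof}

It remains to prove the two propositions.

\subsection{The spectral gap}

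We first prove an isoperimetric inequality for the infinite model in which every $X_j$ is $\F$ itself, with the action by left multiplication.

\begin{lemma}\label{lem:small}
If $T\subset Q$ and $|T|\le m$ then
$$|T|\le h^{-1}\sum_{s\in S}|sT\sm T|+|T\cap B|.$$
\end{lemma}
\begin{proof}
Both sides are additive over the connected components of $T$ in the Schreier graph of $Q$. So we may assume that $T$ is connected. If $T\subset B$ there is nothing to prove. Otherwise let $q\in T$ be good. The map $w\mapsto wq$ induces an injection from the ball of radius $m$ in $\bar\Gamma$ into $Q$, and $T$ is the image of a subset $\tilde T$ of the ball of radius $m-1$. Hence $|sT\sm T|=|s\tilde T\sm\tilde T|$ for all $s\in S$, and (\ref{eq:nonamenable}) applies.
\end{proof}

\begin{lemma}\label{lem:iso}
Let $C=2p\max(1,h^{-1})$. Every finite set $F\subset\Omega(\F^k)$ satisfies
$$|F|\le C\Big(\sum_{g\in\Sigma}|\rho(g)F\sm F|+|F_B|\Big),$$
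where $F_B$ is the part of $F$ which lies over $B$.
\end{lemma}
\begin{proof}
For $u=(i,x)\in I\times\F^k$ let $Z(u)$ be the set of $q\in Q$ such that the reduced word $x_j$ begins with the letter $t_{q,i_j}$, where $j=\col(q)$. The set $Z(u)$ contains at most one point of each colour, so $|Z(u)|\le k$.

We claim that every orbit of $\rho(a)$ contains a point $(q,u)$ with $q\in Z(u)$. Indeed, along the orbit $q$ is fixed, and for $j=\col(q)$ the pair $(i_j,x_j)$ runs through $(l,t_{q,l}z)$, $l\in\Z/p\Z$, for some $z\in\F$. The word $z$ begins with $t_{q,l}^{-1}$ for at most one $l$. Any other value of $l$ gives the required point.

Let $F^\circ$ be the union of the $\rho(a)$-orbits contained in $F$, and let $F_u=\{q:(q,u)\in F\}$. All orbits have $p$ elements. An orbit which meets $F$ without lying in $F$ meets $\rho(a)F\sm F$. Together with the claim this gives
$$|F\sm F^\circ|\le p\,|\rho(a)F\sm F|,\qquad|F^\circ|\le p\sum_u|F_u\cap Z(u)| .$$
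If $|F_u|>m=2pk$ then $|F_u\cap Z(u)|\le k\le|F_u|/(2p)$. If $|F_u|\le m$ we bound $|F_u|$ by Lemma \ref{lem:small}. Summing over $u$ we get
$$|F|\le p\,|\rho(a)F\sm F|+\frac{|F|}2+\frac ph\sum_{s\in S}|\rho(s)F\sm F|+p\,|F_B| .\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gap}]
Let $f$ be a finitely supported function on $\Omega(\F^k)$. Apply Lemma \ref{lem:iso} to the sets $\{|f|^2>t\}$ and integrate over $t>0$. By the Cauchy--Schwarz inequality,
\begin{align*}
\|f\|^2&\le C\Big(\sum_{g\in\Sigma}\big\|\rho(g)|f|^2-|f|^2\big\|_{\ell^1}+\|1_Bf\|^2\Big)\\
&\le2C\|f\|\Big(\sum_{g\in\Sigma}\|\rho(g)f-f\|+\|1_Bf\|\Big).
\end{align*}
Thus the operator
$$\Delta=\sum_{g\in\Sigma}(1-\rho(g))^*(1-\rho(g))+1_B$$
on $\ell^2(\Omega(\F^k))$ satisfies $\Delta\ge2\kappa$, where $\kappa=1/(8C^2(|\Sigma|+1))$. This constant does not depend on $R$.

The formulas defining $\rho(g)$ express it as a matrix, indexed by $Q\times I$, with entries in $\C[\F^k]$. So $\Delta$ is also such a matrix, and it may be evaluated in any unitary representation of $\F^k$. In each of them $0\le\Delta\le b$, where $b=4|\Sigma|+1$. We have just shown that $\|\lambda^{\otimes k}(b-\Delta)\|\le b-2\kappa$. By Lemma \ref{lem:tensor} there are arbitrarily large $X_1,\dots,X_k$ such that $b-\Delta$ has norm at most $b-\kappa$ in the representation $\tau_{X_1}\otimes\dots\otimes\tau_{X_k}$. So $\Delta\ge\kappa$ there. The space on which this operator acts is precisely the range of $\Pi$, and the matrices $\rho(g)$ act on it as $\rho'(g)$.
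\end{proof}

\subsection{Doubling}

Put $\cH=\ell^2(I\times X)$, $\cH'=\ell^2(I\times X\times X)$ and $d=\dim\cH$. A bar denotes entrywise complex conjugation in the standard bases.

\begin{definition}
For an operator $r$ on $\cH$ and $i\in I$, let $r_i:\cH\to\ell^2(X)$ be the $i$-th component of $r$. Define $r^\sharp:\cH\otimes\cH\to\cH'$ to be the operator whose $i$-th component is
$$\frac{r_i\otimes\bar r_i}{\|r_i\|_2},$$
or zero if $r_i=0$.
\end{definition}

\begin{lemma}\label{lem:sharp}
For operators $r,\tilde r$ on $\cH$, $z\in\C$ and $q\in Q$ we have
$$\|r^\sharp\|_2=\|r\|_2,\quad(zr)^\sharp=|z|\,r^\sharp,\quad(a_qr)^\sharp=a_q'r^\sharp,\quad\|r^\sharp-\tilde r^\sharp\|_2\le3\|r-\tilde r\|_2 .$$
\end{lemma}
\begin{proof}
The first two identities are clear. The third holds because $a_q$ permutes the components and multiplies each by a permutation matrix, while $a_q'$ does the same with the tensor square of that matrix. For nonzero vectors $v,w$ in a Hilbert space,
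$$\Big\|\frac{v\otimes\bar v}{\|v\|}-\frac{w\otimes\bar w}{\|w\|}\Big\|\le\|v-w\|+\|w\|\,\Big\|\frac v{\|v\|}-\frac w{\|w\|}\Big\|\le3\|v-w\| .$$
Applying this to each component gives the last inequality.
\end{proof}

Let $Y$ be the Pontryagin dual of $N$. By the spectral theorem there is a projection valued measure $E$ on $Y$ with
$$\sigma(n)=\int y(n)\,dE(y),\qquad\sigma(\gamma)E(U)\sigma(\gamma)^*=E(\gamma U)$$
for $n\in N$, $\gamma\in\Gamma$ and Borel sets $U\subset Y$. This is the only place where we use that all the lamps of $G$ commute.

\begin{definition}
For an isometry $W:\cH\to\cH_\sigma$ let $M_W(U)=W^*E(U)W$. This is a measure on $Y$ with values in the positive operators on the finite dimensional space $\cH$, and $M_W(Y)=1$. Let $\nu$ be a finite measure with respect to which $M_W$ is absolutely continuous, and write $dM_W/d\nu=r(y)^2$ with $r(y)\ge0$. Define a positive operator on $\cH'$ by
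$$\Theta(W)=\int r(y)^\sharp\,\big(r(y)^\sharp\big)^*\,d\nu(y).$$
\end{definition}

By Lemma \ref{lem:sharp} the integrand is positively homogeneous of degree one as a function of the density $r(y)^2$. So $\Theta(W)$ does not depend on $\nu$, and it does not change when $M_W$ is pushed forward by a Borel automorphism of $Y$. Since $M_{\sigma(\gamma)W}(U)=M_W(\gamma^{-1}U)$, we conclude that
\begin{equation}\label{eq:invariant}
\Theta(\sigma(\gamma)W)=\Theta(W)\qquad(\gamma\in\Gamma).
\end{equation}
Also $\tr\Theta(W)=\int\|r\|_2^2\,d\nu=d$.

\begin{lemma}\label{lem:continuity}
If $W,\tilde W$ are isometries and $\|W-\tilde W\|_2=\delta\sqrt d$, then
$$\|\Theta(W)^{1/2}-\Theta(\tilde W)^{1/2}\|_2^2\le9d\,\delta^{1/2}.$$
\end{lemma}
\begin{proof}
For a finite Borel partition $\{U_\alpha\}$ of $Y$ we have
\begin{align*}
\sum_\alpha\|M_W(U_\alpha)-M_{\tilde W}(U_\alpha)\|_1&\le\sum_\alpha\|E(U_\alpha)(W-\tilde W)\|_2\big(\|E(U_\alpha)W\|_2+\|E(U_\alpha)\tilde W\|_2\big)\\
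&\le2d\delta .
\end{align*}
Use a common measure $\nu$, and let $r^2,\tilde r^2$ be the two densities. Taking the supremum over partitions gives $\int\|r^2-\tilde r^2\|_1\,d\nu\le2d\delta$. By (\ref{eq:PS}) and Lemma \ref{lem:sharp}, $\int\|r^\sharp-\tilde r^\sharp\|_2^2\,d\nu\le18d\delta$. Therefore
$$\|\Theta(W)-\Theta(\tilde W)\|_1\le\int\|r^\sharp-\tilde r^\sharp\|_2\big(\|r^\sharp\|_2+\|\tilde r^\sharp\|_2\big)\,d\nu\le2\sqrt d\,\sqrt{18d\delta}\le9d\,\delta^{1/2}.$$
Now apply (\ref{eq:PS}) once more.
\end{proof}

\begin{lemma}\label{lem:lamp}
For every $q\in Q$,
$$\|(a_q'-1)\Theta(W)^{1/2}\|_2^2\le9\,\|\sigma(a)W-Wa_q\|_2^2 .$$
\end{lemma}
\begin{proof}
Since $|y(a)|=1$, Lemma \ref{lem:sharp} shows that the left side equals
$$\int\|(a_q'-1)r(y)^\sharp\|_2^2\,d\nu=\int\big\|(a_qr(y))^\sharp-(y(a)r(y))^\sharp\big\|_2^2\,d\nu .$$
This is at most $9$ times
$$\int\|(a_q-y(a))r(y)\|_2^2\,d\nu=2d-2\re\tr\Big(a_q^*\int y(a)\,dM_W(y)\Big).$$
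The last integral is $W^*\sigma(a)W$, so the right side equals $\|\sigma(a)W-Wa_q\|_2^2$.
\end{proof}

The projection $P_j$ does not involve the coordinate $q$, so we may regard it as an operator on $\cH'$.

\begin{lemma}\label{lem:weight}
$\|P_j\Theta(W)^{1/2}\|_2^2\le2d/(|X_j|-1)$.
\end{lemma}
\begin{proof}
Put $n=|X_j|$. Let $\one,f_1,\dots,f_{n-1}$ be a real orthonormal basis of $\ell^2(X_j)$ in which $\one$ is constant. The $\Sym(X_j)$-invariant subspace of $\ell^2(X_j\times X_j)$ has the orthonormal basis
$$\one\otimes\one,\qquad(n-1)^{-1/2}\sum_\alpha f_\alpha\otimes f_\alpha .$$
If $P$ is the projection onto it and $b$ is a positive operator on $\ell^2(X_j)$, then
\begin{align*}
\tr\big(P(b\otimes\bar b)\big)&=\langle b\one,\one\rangle^2+\frac1{n-1}\sum_{\alpha,\beta}|\langle bf_\alpha,f_\beta\rangle|^2\\
&\le(\tr b)\Big(\langle b\one,\one\rangle+\frac{\tr b}{n-1}\Big).
\end{align*}
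Let $b_i(y)$ be the partial trace of $r_i(y)r_i(y)^*$ over all factors of $\ell^2(X)$ other than $\ell^2(X_j)$. Then $\tr b_i=\|r_i\|_2^2$, and $M_W(Y)=1$ gives $\sum_i\int b_i\,d\nu=(d/n)\cdot1$. Omitting the terms with $b_i=0$, we obtain
$$\tr\big(P_j\Theta(W)\big)=\sum_{i\in I}\int\frac{\tr\big(P(b_i\otimes\bar b_i)\big)}{\tr b_i}\,d\nu\le\frac dn+\frac d{n-1}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:vector}]
Write $\ell^2(\Omega(X))=\bigoplus_{q\in Q}\cH$ and let $V_q$ be the restriction of $V$ to the summand $q$. The hypothesis reads
$$\sum_q\|\sigma(s)V_q-V_{sq}\|_2^2\le\eps^2|Q|d,\qquad\sum_q\|\sigma(a)V_q-V_qa_q\|_2^2\le\eps^2|Q|d .$$
Identify the space of operators on $\cH'$, with the Hilbert--Schmidt norm, with $\cH'\otimes\cK$, so that left multiplication acts on the first factor. Put
$$\xi=(|Q|d)^{-1/2}\big(\Theta(V_q)^{1/2}\big)_{q\in Q}.$$
Each component has squared norm $1/|Q|$. So $\xi$ is a unit vector and $\|1_B\xi\|^2=|B|/|Q|$. The bounds for $\rho'(a)$ and $P_j$ follow by summing Lemmas \ref{lem:lamp} and \ref{lem:weight} over $q$.

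Finally fix $s\in S$ and put $\delta_q=d^{-1/2}\|\sigma(s)V_q-V_{sq}\|_2$. By (\ref{eq:invariant}), Lemma \ref{lem:continuity} and Jensen's inequality,
\begin{align*}
\|\rho'(s)\xi-\xi\|^2&=\frac1{|Q|d}\sum_q\big\|\Theta(\sigma(s)V_q)^{1/2}-\Theta(V_{sq})^{1/2}\big\|_2^2\\
&\le\frac9{|Q|}\sum_q\delta_q^{1/2}\le9\Big(\frac1{|Q|}\sum_q\delta_q^2\Big)^{1/4}\le9\eps^{1/2}.\qedhere
\end{align*}
\end{proof}

\begin{remark}
If $\bar\Gamma$ is residually finite then $Q$ can be taken to be a finite quotient of $\bar\Gamma$, with $B$ empty. Each relation of $G$ then holds exactly for large $R$. So the same permutation matrices show that $G$ is not stable in the operator norm either.
\end{remark}

\end{document}
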